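\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Ha}{\mathbb{H}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\hh}{\hat h}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
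\newtheorem{remark}[equation]{Remark}

\begin{document}

\title[Isospectral hyperbolic 3-manifolds of bounded volume]{Commensurability and a Converse to Sunada's Theorem for Hyperbolic 3-Manifolds of Bounded Volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed orientable hyperbolic $3$-manifold. It is a long-standing question whether the Laplace spectrum of $M$ determines its commensurability class. Reid proved that it does when $M$ is arithmetic. We prove that, for every $V$, it does for all but finitely many $M$ of volume at most $V$. For these $M$ we show more: every closed orientable hyperbolic $3$-manifold isospectral to $M$ comes from Sunada's construction. We also prove commensurability from the set of lengths of closed geodesics alone, with cusps allowed. The proof studies the Jordan projections of the self-joining of $\pi_1(M)$ by its Galois conjugates, at the boundary of the limit cone.
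\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background and setup}

Let $G=\SL_2(\C)$, acting on hyperbolic space $\Ha^3$. In this paper a \emph{manifold} is a connected, orientable, complete hyperbolic $3$-manifold of finite volume. We write it as $M=\Gamma\backslash\Ha^3$ with $\Gamma<G$ a torsion-free lattice, which is possible by \cite{Cul86}. Two manifolds are \emph{commensurable} if they have isometric finite covers.

A loxodromic element $\gamma\in G$ has eigenvalues $z(\gamma)^{\pm1}$ with $|z(\gamma)|>1$. Its \emph{length} is $\ell(\gamma):=2\log|z(\gamma)|$ and its \emph{holonomy} is the angle $2\arg z(\gamma)$. Together they form its \emph{complex length}. The \emph{length set} of $M$, taken without multiplicities, and the \emph{systole} of $M$ are
\[
L(M):=\{\ell(\gamma):\gamma\in\Gamma\text{ loxodromic}\},\qquad \sys(M):=\min L(M).
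\]
Two closed manifolds are \emph{isospectral} if their Laplacians on functions have the same eigenvalues with the same multiplicities. Isospectral manifolds have equal volumes and equal length sets.

The main source of isospectral manifolds is the construction of Sunada \cite{Sun85}. We call two closed manifolds a \emph{Sunada pair} if they are isometric to $\Gamma_1\backslash\Ha^3$ and $\Gamma_2\backslash\Ha^3$, where $\Gamma_1$ and $\Gamma_2$ are subgroups of one lattice $\Lambda<\Isom(\Ha^3)$ and the permutation characters of $\Lambda$ on $\Gamma_1\backslash\Lambda$ and on $\Gamma_2\backslash\Lambda$ are equal. The two members of a Sunada pair are isospectral and commensurable.

Every known pair of isospectral hyperbolic $3$-manifolds is commensurable, and it has been asked for a long time whether this must be so; see \cite{Rei92,Rei14,FM17}. One can also ask when isospectrality has to come from Sunada's construction. We answer both questions for almost all manifolds, in the sense supplied by the theory of J{\o}rgensen and Thurston \cite{Thu79}. For large $V$ there are infinitely many manifolds of volume at most $V$, but for each $\varepsilon>0$ only finitely many of them have systole at least $\varepsilon$.

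\subsection{Statement of the main results}

\begin{theorem}[Commensurability]\label{thm:Comm}
For every $V>0$ there exists $\varepsilon>0$ with the following property. If $M$ and $M'$ are manifolds of volume at most $V$ with $L(M)=L(M')$ and $\sys(M)<\varepsilon$, then $M$ and $M'$ are commensurable.
\end{theorem}

For the Laplace spectrum we obtain a complete description.

\begin{theorem}[Converse to Sunada's theorem]\label{thm:Sunada}
For every $V>0$, all but finitely many closed manifolds $M$ of volume at most $V$ have the following property. A closed manifold $M'$ is isospectral to $M$ if and only if $(M,M')$ is a Sunada pair. In particular, the Laplace spectrum of $M$ determines its commensurability class.
\end{theorem}

Recall that $M=\Gamma\backslash\Ha^3$ has \emph{no hidden symmetries} if $\Gamma$ is normal in its commensurator in $\Isom(\Ha^3)$.

\begin{corollary}[Spectral rigidity]\label{cor:Rigid}
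For every $V>0$, all but finitely many closed manifolds of volume at most $V$ with no hidden symmetries are determined up to isometry, among closed manifolds, by their Laplace spectrum.
\end{corollary}

\begin{remark}
The length spectrum with multiplicities of a closed hyperbolic manifold determines its Laplace spectrum \cite{Kel14}. Hence Theorem~\ref{thm:Sunada} applies to that spectrum as well.
\end{remark}

\begin{remark}
We do not settle the commensurability question for every manifold. For each $V$ a finite set of manifolds is left out. The constant $\varepsilon$ comes from a compactness argument, and we give no bound for it.
\end{remark}

\subsection{Commensurability with respect to complex lengths}

When holonomies are recorded along with lengths, the second manifold needs no volume bound.

\begin{theorem}\label{thm:Complex}
For every $V>0$, all but finitely many manifolds $M$ of volume at most $V$ have the following property. Every manifold, of any volume, with the same set of complex lengths as $M$ is commensurable with $M$.
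\end{theorem}

\subsection{Comparison with the arithmetic case}

Reid \cite{Rei92} proved that an arithmetic hyperbolic $2$- or $3$-manifold is determined up to commensurability by its complex length spectrum. Chinburg--Hamilton--Long--Reid \cite{CHLR08} showed that the rational multiples of the real lengths suffice for arithmetic $3$-manifolds, which covers the Laplace spectrum. Prasad--Rapinchuk \cite{PR09} treated arithmetic locally symmetric spaces in general. In higher rank there are isospectral spaces that are not commensurable \cite{LSV06}. For recent work on congruence manifolds and on the construction of Vign\'eras \cite{Vig80}, see Katz--McReynolds \cite{KM26}.

These proofs recover a number field and an algebra over it from the spectrum. Such data determine the commensurability class of an arithmetic manifold, but not of a general one. Our method is complementary. It compares the length of a closed geodesic with the height of its eigenvalue. For an arithmetic manifold the two are proportional, and the method gives nothing.

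\subsection{Some related results}

Wolpert \cite{Wol79} proved that a generic closed hyperbolic surface is determined by its spectrum, and Pesce \cite{Pes97} proved a converse to Sunada's theorem for generic Riemannian metrics. Both results rely on varying the metric, which Mostow rigidity rules out here.

Hodgson--Masai \cite{HM13} found infinite sequences of Dehn fillings that are determined by their volumes, and so by their spectra. As far as we know, the only non-arithmetic $3$-manifolds for which the question had been answered are those singled out by their volume in this way. In the other direction, Millichap \cite{Mil17} and Futer--Millichap \cite{FM17} constructed incommensurable manifolds with equal volumes and with arbitrarily long initial segments of their length spectra in common. Equal length sets do not force equal volumes \cite{LMNR07}, so Theorem~\ref{thm:Sunada} has no analogue for length sets.

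\subsection{Example: Dehn fillings}

Let $N$ be a cusped manifold, for instance a hyperbolic link complement. Every hyperbolic Dehn filling of $N$ has smaller volume than $N$ \cite{Thu79}. Hence we have the following.

\begin{corollary}
Among the closed manifolds obtained by Dehn filling on $N$, all but finitely many are determined up to commensurability by their Laplace spectrum.
\end{corollary}

\subsection{Outline of the proof of Theorem~\ref{thm:Comm}}

Our setting resembles that of Chow--Fromm \cite{CF23}. They sort closed orbits by a linear form in the Jordan projection, and they produce closed orbits from almost closed ones while controlling both Jordan projection and holonomy. Applied to a self-joining of a Kleinian group, this yields a rigidity statement.

We consider the self-joining of $\Gamma$ by all of its Galois conjugates, at all places of a number field. The Jordan projection of $\gamma$ in this self-joining depends only on $\tr\gamma$. So does the linear form
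\[
\kappa\,\ell(\gamma)-\hh(\gamma),
\]
where $\hh(\gamma)$ is twice the Weil height of $z(\gamma)$ and $\kappa$ is the supremum of $\hh/\ell$. We call this number the \emph{defect} of $\gamma$.

The forms used in \cite{CF23} select a direction in the interior of the limit cone. There closed orbits are abundant, and local mixing counts them. Our form selects the boundary of the cone, where closed orbits can be scarce enough to be listed. We use the language of self-joinings and limit cones from \cite{CF23} and none of its theorems. The proof has three parts.

First, suppose that $M$ has bounded volume and small systole. We show that $\kappa$ is attained by a short geodesic, and that every element of bounded defect is conjugate to a product of boundedly many factors, each of which either is a power of a short geodesic or lies in a finite set (Proposition~\ref{prop:Filling}). The arithmetic input is Zhang's theorem on points of small height. Heights were applied to Dehn filling earlier, for other purposes, by Hodgson and by Jeon \cite{Jeo16}.

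Second, let $g_1,\dots,g_k$ be conjugates of an element of defect zero, and consider
\[
W(n)=g_1^{n_1}\cdots g_k^{n_k}w,\qquad n\in\Z^k .
\]
These elements have bounded defect when all $n_i$ are large. For suitable $w$, the length of $W(n)$ determines its holonomy up to sign, by a Galois argument of the kind used in \cite{CHLR08,PR09}. So an element of $\Gamma'$ of the same length has bounded defect too. It is therefore a product of the same shape, and the equality of traces is an exponential Diophantine equation. Laurent's theorem turns this equation into an identity. That theorem was applied to products of powers of matrices in \cite{CRRZ22}.

Third, we show that such an identity can only come from a conjugation (Proposition~\ref{prop:Chain}). This gives an isometry carrying a large finite set of axes of $\Gamma$ to axes of $\Gamma'$, and commensurability follows. The argument identifies every closed geodesic whose length is that of $W(n)$. This is what is needed for Theorem~\ref{thm:Sunada}.

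\subsection*{Organization}

Section~\ref{sec:Chains} proves the trace rigidity statement. Section~\ref{sec:Heights} fixes notation for heights and shows how to recover a holonomy from a length. Section~\ref{sec:Fillings} describes the elements of bounded defect in a manifold with small systole. Section~\ref{sec:Determined} constructs closed geodesics that are determined by their lengths, and Section~\ref{sec:Proofs} deduces the main results.

\section{Trace rigidity for chains}\label{sec:Chains}

Write $D(x):=\mathrm{diag}(x,x^{-1})$, and index the rows and columns of $2\times2$ matrices by the signs $\pm$. We identify these signs with $\pm1$.

\subsection{Chains}

Let $\mathcal Z$ be a free abelian group of finite rank.

\begin{definition}[Chain]
A \emph{chain} of length $m$ over $\mathcal Z$ is an expression
\[
F(\nu)=b_1^{a_1(\nu)}\cdots b_m^{a_m(\nu)}w,\qquad \nu\in\mathcal Z,
\]
where the $b_j\in G$ are loxodromic, $w\in G$, and the \emph{exponents} $a_j:\mathcal Z\to\Z$ are homomorphisms. Let $B_j$ be the axis of $b_j$ and put $B_{m+1}:=wB_1$. The chain is \emph{reduced} if, for $1\le j\le m$, we have $a_j\ne0$ and the geodesics $B_j$ and $B_{j+1}$ have no common endpoint.
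\end{definition}

The \emph{rotation} and the \emph{reversal} of $F$ are the chains
\[
b_2^{a_2}\cdots b_m^{a_m}(wb_1w^{-1})^{a_1}w
\qquad\text{and}\qquad
b_m^{-a_m}\cdots b_1^{-a_1}w^{-1}.
\]
They are reduced if $F$ is. Their values at $\nu$ are conjugate to $F(\nu)$ and to $F(\nu)^{-1}$, respectively, within the group generated by the $b_j$ and $w$.

Choose $e_j\in G$ with $b_j=e_jD(z_j)e_j^{-1}$, where $z_j$ is either eigenvalue of $b_j$. Put
\[
e_{m+1}:=we_1,\qquad \delta_j:=e_j^{-1}e_{j+1},\qquad y_j(\nu):=z_j^{a_j(\nu)}.
\]
Then $F=e_1D(y_1)\delta_1\cdots D(y_m)\delta_me_1^{-1}$. Reading indices modulo $m$, we get
\begin{equation}\label{eqn:Trace}
\tr F=\sum_{\epsilon\in\{\pm\}^m}\ \prod_{j=1}^m\delta_j(\epsilon_j,\epsilon_{j+1})\,y_j^{\epsilon_j}.
\end{equation}
If $F$ is reduced, then all four entries of each $\delta_j$ are nonzero. Choosing the other eigenvalue of $b_j$ replaces $y_j$ by $y_j^{-1}$.

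\subsection{Trace rigidity}

\begin{proposition}[Trace rigidity]\label{prop:Chain}
Let $F=b_1^{a_1}\cdots b_k^{a_k}w$ and $F'=(b_1')^{a_1'}\cdots(b_m')^{a_m'}w'$ be reduced chains over $\mathcal Z$. Suppose that $k\ge4$, that $a_1,\dots,a_k$ are linearly independent, and that $\tr F=\tr F'$ or $\tr F=-\tr F'$ identically on $\mathcal Z$. Then $m=k$. Moreover, after applying rotations and possibly a reversal to $F'$, there exists $\sigma\in G$ such that
\begin{enumerate}
\item $\sigma w\sigma^{-1}=\pm w'$;
\item for each $i$, some nontrivial power of $\sigma b_i\sigma^{-1}$ is a power of $b_i'$.
\end{enumerate}
\end{proposition}

\begin{proof}
Changing the sign of $w'$, we may assume that $\tr F=\tr F'$. Expand both sides by \eqref{eqn:Trace}, with data $(e_i,\delta_i,x_i)$ for $F$ and $(e_j',\delta_j',y_j)$ for $F'$. The $x_i$ and $y_j$ are characters of $\mathcal Z$ with values in a finitely generated subgroup of $\C^\times$. After passing to a subgroup of finite index in $\mathcal Z$, they generate a torsion-free group $\mathcal X$. The $x_i$ are multiplicatively independent and the $y_j$ are nontrivial. Distinct characters are linearly independent, so $\tr F=\tr F'$ is an identity in the group ring $\C[\mathcal X]$.

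Given a homomorphism $\varphi:\mathcal X\to\R$, the \emph{leading form} of a nonzero element of $\C[\mathcal X]$ is the sum of those of its terms on which $\varphi$ is largest. We compare leading forms in four steps.

\smallskip
{\bf Step 1:} Each $y_j$ is a rational power of one of the $x_i$.

If $\varphi$ vanishes on none of the $x_i$ and $y_j$, then each side has exactly one leading term. This gives
\[
\sum_i|\varphi(x_i)|=\sum_j|\varphi(y_j)|,
\]
and by continuity this holds for all $\varphi$. Compare the hyperplanes along which the two sides fail to be differentiable. We find that each $y_j$ is a rational power of some $x_i$ in $\mathcal X\otimes\Q$. Choosing the eigenvalues of the $b_j'$ suitably, we obtain a partition $\Z/m\Z=J_1\sqcup\dots\sqcup J_k$ such that
\[
y_j=x_i^{r_j}\text{ with }r_j>0\text{ for }j\in J_i,\qquad \sum_{j\in J_i}r_j=1.
\]
From now on we work in the ring of Laurent polynomials in $x_1^{1/N},\dots,x_k^{1/N}$, where $N$ is a common denominator of the $r_j$.

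We record the shape of the other leading forms. Suppose that $\varphi(x_i)=0$ exactly for the $i$ in a proper subset $S$ of the indices, and put $J=\bigcup_{i\in S}J_i$. Consider the terms of $\tr F'$ with $\epsilon_j=\sgn\varphi(y_j)$ for all $j\notin J$. Their sum is a nonzero constant times $\prod_{i\notin S}x_i^{\sgn\varphi(x_i)}$ times the product, over the maximal arcs $[p,q]$ of $J$, of
\begin{equation}\label{eqn:Arc}
\text{the $(\epsilon_{p-1},\epsilon_{q+1})$ entry of }\ \delta_{p-1}'D(y_p)\delta_p'\cdots D(y_q)\delta_q'.
\end{equation}
The polynomial \eqref{eqn:Arc} contains both monomials $(y_p\cdots y_q)^{\pm1}$ with nonzero coefficients, so it is neither zero nor a unit. In particular the sum just described is the leading form of $\tr F'$. The same description holds for $\tr F$.

\smallskip
{\bf Step 2:} The sets $J_i$ are arcs, and they occur in cyclic order.

Take $S=\{i,i+1\}$. Up to a unit, the leading form of $\tr F$ is
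\[
(\alpha+\beta X^{2N})+(\alpha'+\beta'X^{2N})Y^{2N},\qquad X=x_i^{1/N},\quad Y=x_{i+1}^{1/N}.
\]
Its matrix of coefficients is obtained from $\delta_i$ by scaling rows and columns by nonzero numbers. Hence $\alpha\beta\alpha'\beta'\ne0$ and $\alpha\beta'\ne\alpha'\beta$. The two brackets are therefore coprime and have simple roots, and the polynomial is irreducible by Eisenstein's criterion. So there is only one factor \eqref{eqn:Arc}, which means that $J_i\cup J_{i+1}$ is an arc.

Since $k\ge4$, the arcs $J_{i-1}\cup J_i$ and $J_i\cup J_{i+1}$ both miss $J_{i+2}$. Their intersection $J_i$ is then an arc, and its two neighbors are $J_{i-1}$ and $J_{i+1}$. After rotations and possibly a reversal of $F'$, the arcs $J_1,\dots,J_k$ are consecutive intervals of $\{1,\dots,m\}$, in this order.

\smallskip
{\bf Step 3:} Each $J_i$ has one element.

Write $J_i=[p,q]$ and $R:=D(y_p)\delta_p'\cdots\delta_{q-1}'D(y_q)$. Take $S=\{i\}$, and let the signs of $\varphi(x_{i-1})$ and $\varphi(x_{i+1})$ run through all four possibilities. Comparing leading forms, we see that all four entries of $\delta_{p-1}'R\delta_q'$ are linear combinations of $x_i$ and $x_i^{-1}$. The same is then true of the entries of $R$.

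Suppose that $p<q$. The term of highest degree in the $(+,-)$ entry of $R$ is a nonzero multiple of $x_i^{1-2r_q}$. Since $0<r_q<1$, this is a contradiction. Thus $m=k$ and $y_i=x_i$ for all $i$.

\smallskip
{\bf Step 4:} We construct $\sigma$.

Put $q_i(\epsilon,\epsilon'):=\delta_i'(\epsilon,\epsilon')/\delta_i(\epsilon,\epsilon')$. Equating coefficients gives
\begin{equation}\label{eqn:Gauge}
\prod_iq_i(\epsilon_i,\epsilon_{i+1})=1\qquad\text{for all }\epsilon\in\{\pm\}^k.
\end{equation}
Varying only $\epsilon_i$ and $\epsilon_{i+1}$, we find $q_i(+,+)q_i(-,-)=q_i(+,-)q_i(-,+)$. Hence $\delta_i'=s_i\delta_it_i$ with $s_i,t_i$ diagonal, and we may take $\det s_i=1$. Varying only $\epsilon_{i+1}$ in \eqref{eqn:Gauge}, we find that $t_is_{i+1}$ is scalar. Taking determinants, we get $\delta_i'=\pm s_i\delta_is_{i+1}^{-1}$, where $s_{k+1}=s_1$.

It follows that $\sigma:=e_i's_ie_i^{-1}$ is independent of $i\in\{1,\dots,k+1\}$ up to sign. Comparing $i=1$ with $i=k+1$ gives (1). Since $y_i=x_i$, we also have $\sigma b_i^{a_i(\nu)}\sigma^{-1}=(b_i')^{a_i'(\nu)}$ for all $\nu$ in our finite index subgroup of $\mathcal Z$. This gives (2).
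\end{proof}

\section{Heights and Jordan projections}\label{sec:Heights}

We use freely that every lattice in $G$ is conjugate into $\SL_2(K)$ for some number field $K$, and that it contains an element $\gamma$ with $(\tr\gamma)^2\notin\R$ \cite[Chapter 3]{MR03}. In a discrete group, two loxodromic axes with a common endpoint are equal.

\subsection{The Galois self-joining}

Let $K\subset\C$ be a number field. For a place $v$ of $K$, let $|\cdot|_v$ extend the usual absolute value of $\Q$ at the place below $v$, and put $d_v:=[K_v:\Q_v]/[K:\Q]$. The Weil height of $x\in K$ is $h(x):=\sum_vd_v\log\max(1,|x|_v)$.

A subgroup of $\SL_2(K)$ embeds diagonally in $\prod_v\SL_2(K_v)$, and this is its self-joining by all Galois conjugates. Let $\gamma\in\SL_2(K)$ have an eigenvalue $z\in K$. The Cartan and Jordan projections of $\gamma$ in the self-joining are the vectors $(\log\|\gamma\|_v)_v$ and $(\left|\log|z|_v\right|)_v$. Here $\|\cdot\|_v$ is the operator norm for the Euclidean norm if $v$ is archimedean, and for the supremum norm otherwise. We put
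\[
h(\gamma):=\sum_vd_v\log\|\gamma\|_v,\qquad \hh(\gamma):=\sum_vd_v\left|\log|z|_v\right|=2h(z).
\]
These numbers do not depend on $K$, and they satisfy
\begin{equation}\label{eqn:Heights}
h(\gamma\gamma')\le h(\gamma)+h(\gamma'),\qquad h(\tr\gamma)-\log2\le\hh(\gamma)\le h(\gamma).
\end{equation}
The number $\hh(\gamma)$ depends only on $\tr\gamma$ up to sign and Galois conjugation. In particular it is defined on every lattice in $G$.

\begin{definition}[$\kappa$-finite lattice]\label{def:Finite}
Let $\kappa>0$. A torsion-free lattice $\Gamma<G$ is \emph{$\kappa$-finite} if there is a finite set $\mathcal C\subset\Gamma$ of primitive loxodromic elements, called \emph{cores}, with the following property. For every $B>0$ there exist $r\ge1$ and a finite set $E\subset\Gamma$ such that every loxodromic $\gamma\in\Gamma$ with $\hh(\gamma)\ge\kappa\ell(\gamma)-B$ is conjugate in $\Gamma$ to
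\begin{equation}\label{eqn:Template}
f_1c_1^{m_1}\cdots f_rc_r^{m_r}\qquad\text{for some }f_j\in E,\ c_j\in\mathcal C,\ m_j\in\Z.
\end{equation}
\end{definition}

If $\Gamma$ is $\kappa$-finite, then it is $\kappa'$-finite for all $\kappa'\ge\kappa$. Its conjugates in $G$ and its complex conjugate $\overline\Gamma$ are also $\kappa$-finite.

\subsection{Recovering the holonomy from the length}

Let $K\subset\C$ be a finite Galois extension of $\Q$. We call $\gamma\in\SL_2(K)$ \emph{generic} if its eigenvalue $z$ satisfies $\bar z\notin K(z)$.

\begin{lemma}\label{lem:Holonomy}
Let $\gamma\in\SL_2(K)$ be loxodromic and generic. If $\gamma'\in G$ is loxodromic with $\tr\gamma'\in K$ and $\ell(\gamma')=\ell(\gamma)$, then $\tr\gamma'=\pm\tr\gamma$ or $\overline{\tr\gamma'}=\pm\tr\gamma$.
\end{lemma}

\begin{proof}
Put $z=z(\gamma)$ and $u=z(\gamma')$, so that $z\bar z=u\bar u$. There exists $\tau\in\Gal(\Qbar/K)$ with $\tau(z)=z$ and $\tau(\bar z)=\bar z^{-1}$. Since $\tau$ fixes $\tr\gamma'$ and its complex conjugate, it sends $u$ to $u^{\pm1}$ and $\bar u$ to $\bar u^{\pm1}$. Thus $z/\bar z=u^{\pm1}\bar u^{\pm1}$. The left side has modulus one, so the two signs are opposite. Multiplying by $z\bar z=u\bar u$ gives $z^2=u^2$ or $z^2=\bar u^2$.
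\end{proof}

\begin{lemma}\label{lem:Generic}
Let $\Lambda<\SL_2(K)$ be a lattice in $G$ and let $\Lambda_0\lhd\Lambda$ have finite index. Every coset of $\Lambda_0$ contains a coset of a finite index subgroup $\Lambda_1\lhd\Lambda$ that consists of generic elements.
\end{lemma}

\begin{proof}
Let $p$ be a large prime that splits completely in $K$, and let $\mathfrak p$ lie above it. Consider the homomorphism
\[
\Lambda\to\SL_2(\F_p)\times\SL_2(\F_p),\qquad\gamma\mapsto(\gamma\bmod\mathfrak p,\ \bar\gamma\bmod\mathfrak p).
\]
We claim that it maps $\Lambda_0$ onto the product. By Dickson's classification, the proper subgroups of the groups $\SL_2(\F_p)$ satisfy a common nontrivial law. This law fails in $\Lambda_0$, which contains a nonabelian free group. So $\Lambda_0$ maps onto each factor when $p$ is large. If it did not map onto the product, Goursat's lemma would show that the two components differ by an automorphism of $\PSL_2(\F_p)$. Such automorphisms come from $\PGL_2(\F_p)$. Then $(\tr\gamma)^2$ and its complex conjugate would be congruent modulo $\mathfrak p$ for all $\gamma\in\Lambda_0$, which is false for large $p$. This proves the claim.

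Let $\Lambda_1$ be the kernel of the map on $\Lambda_0$. Choose $w$ in the given coset so that its first component has distinct eigenvalues in $\F_p$ and its second has irreducible characteristic polynomial. For $\gamma\in w\Lambda_1$, Hensel's lemma shows that $K(z)$ embeds in $K_{\mathfrak p}$ over $K$. The characteristic polynomial of $\bar\gamma$ has no root in $K_{\mathfrak p}$, so $\bar z\notin K(z)$.
\end{proof}

\section{Dehn fillings and geodesics of bounded defect}\label{sec:Fillings}

This section is devoted to the following statement.

\begin{proposition}\label{prop:Filling}
For every $V>0$ there exists $\varepsilon>0$ with the following property. If $M=\Gamma\backslash\Ha^3$ has volume at most $V$ and $\sys(M)<\varepsilon$, then there is a loxodromic $c\in\Gamma$ such that $\Gamma$ is $\kappa$-finite for $\kappa=\hh(c)/\ell(c)$.
\end{proposition}

Let $M_j=\Gamma_j\backslash\Ha^3$ be any sequence of manifolds of volume at most $V$ with $\sys(M_j)\to0$. It suffices to prove the conclusion for all large $j$ in some subsequence. In this section, implied constants are independent of $j$, and $o(\cdot)$ refers to $j\to\infty$.

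\subsection{The geometric limit}

We recall what the theorems of J{\o}rgensen and Thurston give; see \cite[Chapter 5]{Thu79} and \cite[Chapter E]{BP92}. After passing to a subsequence, the $M_j$ are Dehn fillings of one cusped manifold $N$ along a fixed nonempty set $I$ of its cusps, and they converge geometrically to $N$.

Let $\pi=\pi_1(N)$, with peripheral subgroups $\pi_i=\langle\mu_i,\lambda_i\rangle\cong\Z^2$ for $1\le i\le s$. After conjugation, the filling maps $\rho_j:\pi\twoheadrightarrow\Gamma_j<G$ converge to a lift $\rho_\infty$ of the holonomy of $N$. For $i\in I$, the group $\rho_j(\pi_i)$ is generated by a primitive loxodromic element $c_i=c_{i,j}$. For $i\notin I$ it is a parabolic group of rank two.

Let $o\in\Ha^3$ be the point fixed by $\mathrm{SU}(2)$, so that $d(o,\gamma o)=2\log\|\gamma\|$. There are constants $\varepsilon_0,D_0>0$ and a finite set $E_0\subset\pi$ such that the following hold for large $j$.
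\begin{enumerate}
\item[(G1)] The components of the preimage in $\Ha^3$ of the $\varepsilon_0$-thin part of $M_j$ are the $\Gamma_j$-translates of open convex sets $T_1,\dots,T_s$. Distinct components are at distance at least $\varepsilon_0$, and the stabilizer of $T_i$ is $\rho_j(\pi_i)$. For $i\notin I$, the set $T_i$ is a horoball. For $i\in I$, it is the $R_i$-neighborhood of the axis of $c_i$, and $R_i\to\infty$.
\item[(G2)] Every point outside these components is within $D_0$ of $\Gamma_jo$. Every point of $\partial T_i$ is within $D_0$ of $\rho_j(\pi_i)o$.
\item[(G3)] Every $\gamma\in\Gamma_j$ with $d(o,\gamma o)\le2D_0+2\varepsilon_0$ lies in $\rho_j(E_0)$.
\end{enumerate}

\subsection{Heights of the holonomy representations}

Put
\[
H_j:=\sum_{i\in I}\bigl(\hh(\rho_j(\mu_i))+\hh(\rho_j(\lambda_i))\bigr),\qquad
\kappa_j:=\max_{i\in I}\frac{\hh(c_i)}{\ell(c_i)}.
\]
For $i\in I$, the elements $\rho_j(\mu_i)$ and $\rho_j(\lambda_i)$ are powers of $c_i$, and they converge to parabolic elements. Therefore
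\begin{equation}\label{eqn:SmallH}
H_j\le\kappa_j\sum_{i\in I}\bigl(\ell(\rho_j(\mu_i))+\ell(\rho_j(\lambda_i))\bigr)=o(\kappa_j).
\end{equation}

We will use the following theorem of Zhang \cite{Zha95}; see also \cite[Chapter 4]{BG06}.

\begin{theorem}[Zhang]\label{thm:Zhang}
Let $X\subset\mathbb G_m^n$ be an irreducible closed subvariety over $\Qbar$. Suppose that for every $\eta>0$, the points of $X(\Qbar)$ whose coordinates have height less than $\eta$ are Zariski dense. Then $X$ is a translate of a subtorus by a torsion point.
\end{theorem}

\begin{lemma}\label{lem:HeightBound}
We have $\liminf_jH_j>0$. Moreover, after conjugating the $\rho_j$ by a convergent sequence, they take values in $\SL_2(\Qbar)$ for large $j$, and $h(\rho_j(\gamma))=O(H_j)$ for each fixed $\gamma\in\pi$.
\end{lemma}

\begin{proof}
Choose $\alpha,\beta\in\pi$ whose images under $\rho_\infty$ are loxodromic with distinct axes. Call a representation $\rho:\pi\to G$ \emph{normalized} if $\rho(\alpha)$ is diagonal and the upper right entry of $\rho(\beta)$ is $1$. Conjugating by a convergent sequence, we may assume that $\rho_\infty$ and the $\rho_j$ are normalized. This does not affect (G1)--(G3), apart from the choice of $D_0$ and $E_0$. A representation near $\rho_\infty$ has at most two normalized conjugates.

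Let $\mathcal R$ be the affine variety over $\Q$ of tuples $(\rho,(P_i,Q_i)_{1\le i\le s})$, where $\rho$ is normalized and
\[
P_i+P_i^{-1}=\tr\rho(\mu_i),\qquad Q_i+Q_i^{-1}=\tr\rho(\lambda_i).
\]
Let $e:\mathcal R\to\mathbb G_m^{2s}$ be the projection to the eigenvalues. Lift $\rho_j$ to points $y_j\in\mathcal R$. They converge to a point $y_\infty$ over $\rho_\infty$ with $e(y_\infty)\in\{\pm1\}^{2s}$. The coordinates of $e(y_j)$ are algebraic, and their heights add up to $H_j/2$.

A representation near $\rho_\infty$ that is parabolic on all peripheral subgroups is conjugate to $\rho_\infty$, by local rigidity \cite{GR70}. So $y_\infty$ is an isolated point of its fiber under $e$. The points that are isolated in their fibers form a Zariski open set $\mathcal U$, which therefore contains $y_j$ for large $j$. In particular $y_j$ is algebraic.

On $\mathcal U(\Qbar)$, the height of each coordinate $x$ is $O(1+h(e))$, where $h(e)$ is the sum of the heights of the coordinates of $e$. To see this, let $Y\subset\mathcal U$ be irreducible and closed. Since $e|_Y$ has finite fibers, $x$ satisfies on $Y$ a polynomial equation whose coefficients are polynomials in $e$, with a leading coefficient that does not vanish identically on $Y$. This gives the bound outside a proper closed subset of $Y$, and Noetherian induction completes the argument. Hence $h(\rho_j(\gamma))=O(1+H_j)$, and it remains to prove that $\liminf H_j>0$.

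Suppose that $H_j\to0$ along a subsequence. Passing to a further subsequence, we may assume that the Zariski closure $Y$ of the $y_j$ is irreducible and that every infinite subsequence is dense in it. By Theorem~\ref{thm:Zhang}, the closure $X$ of $e(Y)$ is a translate of a subtorus. It contains $e(y_\infty)$ and the points $e(y_j)\ne e(y_\infty)$, so it has positive dimension.

The map $e:Y\to X$ is dominant and $y_\infty$ is isolated in its fiber, so $\dim Y=\dim X$. As $X$ is smooth, $e$ maps every neighborhood of $y_\infty$ in $Y(\C)$ onto a neighborhood of $e(y_\infty)$ in $X(\C)$. Now $X$ contains real points other than $e(y_\infty)$ and arbitrarily close to it, on a translate of a one-parameter subgroup. So there are representations $\rho$ arbitrarily close to $\rho_\infty$ for which all $P_i,Q_i$ are real and not all of them are $\pm1$.

Since $\rho(\lambda_i)$ commutes with the non-scalar matrix $\rho(\mu_i)$, we can write $\rho(\lambda_i)=a_i\mathrm{Id}+\tau_i\,\rho(\mu_i)$ with $\tau_i$ continuous in $\rho$. At $\rho_\infty$, the number $\tau_i$ is the shape of the $i$-th cusp up to sign, which is not real. Comparing eigenvalues gives
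\[
Q_i-Q_i^{-1}=\pm\tau_i(P_i-P_i^{-1}).
\]
If $P_i$ and $Q_i$ are real and $\tau_i$ is not, then both sides vanish, so $P_i,Q_i\in\{\pm1\}$. This is a contradiction.
\end{proof}

By \eqref{eqn:SmallH} and Lemma~\ref{lem:HeightBound}, we have $\kappa_j\to\infty$.

\begin{lemma}\label{lem:Peripheral}
The following estimates hold uniformly.
\begin{enumerate}
\item If $i\in I$ and $m\in\Z$, then $h(c_i^m)\le\kappa_j|m|\ell(c_i)+O(H_j)$.
\item If $i\notin I$ and $\gamma\in\rho_j(\pi_i)$, then $h(\gamma)\le d(o,\gamma o)+O(H_j)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), note that $\rho_j(\mu_i)$ is a nontrivial power of $c_i$ for large $j$. So $c_i^m=z^m\Pi_++z^{-m}\Pi_-$, where $z=z(c_i)$ and $\Pi_\pm$ are the spectral projections of $\rho_j(\mu_i)$. The entries of $\Pi_\pm$ are fixed rational functions of the entries and eigenvalues of $\rho_j(\mu_i)$. They have height $O(H_j)$ by Lemma~\ref{lem:HeightBound}. Hence $h(c_i^m)\le|m|\hh(c_i)+O(H_j)$.

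For (2), write $\rho_j(\mu_i)=\pm(\mathrm{Id}+Y)$ and $\rho_j(\lambda_i)=\pm(\mathrm{Id}+Y')$ with $Y,Y'$ nilpotent. Then $\gamma=\pm(\mathrm{Id}+aY+bY')$ for some integers $a,b$, so
\[
h(\gamma)\le\log(1+|a|+|b|)+O(H_j).
\]
The matrices $Y,Y'$ converge to matrices that are linearly independent over $\R$. Therefore $1+|a|+|b|=O(\|\gamma\|)$, and (2) follows.
\end{proof}

\subsection{Cutting a closed geodesic}

\begin{proof}[Proof of Proposition~\ref{prop:Filling}]
We show that for large $j$ the lattice $\Gamma_j$ is $\kappa_j$-finite with cores $\{c_i:i\in I\}$. Let $\gamma\in\Gamma_j$ be loxodromic. We may assume that it is not conjugate to a power of a core. Its closed geodesic is then not contained in the thin part. Let $\theta$, $t_{\mathrm{tube}}$ and $t_{\mathrm{cusp}}$ be the lengths that it spends in the thick part, in the tubes and in the cusps. Their sum is $\ell(\gamma)$.

Cut the closed geodesic wherever it enters or leaves the thin part. By (G1), each thick arc has length at least $\varepsilon_0$. Subdivide each thick arc into pieces of length between $\varepsilon_0$ and $2\varepsilon_0$. The total number $n$ of thick and thin pieces is at most $2\theta/\varepsilon_0$.

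Lift the cut points to consecutive points $x_a$, $a\in\Z$, on the axis of $\gamma$, with $x_{a+n}=\gamma x_a$. Using (G2), choose $\gamma_a\in\Gamma_j$ with $d(\gamma_ao,x_a)\le D_0$ and $\gamma_{a+n}=\gamma\gamma_a$. When $x_a$ is an endpoint of a thin piece in a translate $T$ of $T_i$, we choose $\gamma_a$ so that $T=\gamma_aT_i$. Put $s_a:=\gamma_a^{-1}\gamma_{a+1}$. Then
\[
\gamma_0^{-1}\gamma\gamma_0=s_0s_1\cdots s_{n-1}.
\]
Let $t$ be the length of the piece $[x_a,x_{a+1}]$, so that $d(o,s_ao)\le t+2D_0$. We bound $h(s_a)$ in each of three cases.

If the piece is thick, then $s_a\in\rho_j(E_0)$ by (G3), and $h(s_a)=O(H_j)$.

If the piece lies in a cusp, then $s_a\in\rho_j(\pi_i)$ for some $i\notin I$. By Lemma~\ref{lem:Peripheral}(2), we have $h(s_a)\le t+O(H_j)$.

If the piece lies in a tube $T=\gamma_aT_i$, then $s_a=c_i^m$ for some $m$. The nearest point projections of $\gamma_ao$ and $\gamma_{a+1}o$ to the axis of $T$ are at distance $|m|\ell(c_i)$. This projection is $1$-Lipschitz, and it contracts curves at distance at least $R$ from the axis by the factor $1/\cosh R$. The segments $[\gamma_ao,x_a]$ and $[x_{a+1},\gamma_{a+1}o]$ stay at distance at least $R_i-D_0$ from the axis. Hence
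\[
|m|\ell(c_i)\le t+\frac{2D_0}{\cosh(R_i-D_0)}=t+o(1).
\]
By Lemma~\ref{lem:Peripheral}(1) and \eqref{eqn:SmallH}, we get $h(s_a)\le\kappa_jt+o(\kappa_j)$.

All error terms are uniform in $\gamma$. Adding these bounds and using \eqref{eqn:Heights} and \eqref{eqn:SmallH}, we obtain
\[
\hh(\gamma)\le\kappa_jt_{\mathrm{tube}}+t_{\mathrm{cusp}}+\theta\cdot o(\kappa_j).
\]
Since $\kappa_j\to\infty$, for all large $j$ and all such $\gamma$ we have
\[
\kappa_j\ell(\gamma)-\hh(\gamma)\ge\frac{\kappa_j}{2}\,(\theta+t_{\mathrm{cusp}}).
\]

Fix such a $j$, and suppose that the left side is at most $B$. Then $n$ is bounded in terms of $B$, and so is the length of each piece outside the tubes. The corresponding $s_a$ lie in a finite subset of $\Gamma_j$ that depends only on $B$, and the other $s_a$ are powers of cores. Inserting trivial factors, we obtain the form \eqref{eqn:Template}.
\end{proof}

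\section{Closed geodesics determined by their lengths}\label{sec:Determined}

The goal of this section is Theorem~\ref{thm:Determined}, from which all the main results follow. Commensurability of lattices refers to their images in $\Isom(\Ha^3)$.

\subsection{Preparatory lemmas}

The first lemma is the closing estimate that we need. It controls the Jordan projection of a chain at all places at once.

\begin{lemma}\label{lem:Closing}
Let $W(n)=g_1^{n_1}\cdots g_k^{n_k}w$ be a reduced chain over $\Z^k$ with entries in $\SL_2(\Qbar)$, where all $g_i$ are conjugate to one element $g$. If $\min_in_i$ is sufficiently large, then $W(n)$ is loxodromic and
\[
\ell(W(n))=\ell(g)\sum_in_i+O(1),\qquad\hh(W(n))\ge\hh(g)\sum_in_i-O(1).
\]
\end{lemma}

\begin{proof}
Put $z=z(g)$. By \eqref{eqn:Trace}, we have $\tr W(n)=\sum_\epsilon\alpha_\epsilon z^{\epsilon\cdot n}$ with all $\alpha_\epsilon$ algebraic and nonzero. In a number field containing these numbers, there are finitely many places $v$ with $|z|_v\ne1$. At each of them one of the two terms with constant $\epsilon$ dominates as $\min_in_i\to\infty$. So
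\[
\log|\tr W(n)|_v=\left|\log|z|_v\right|\sum_in_i+O(1).
\]
The place given by the inclusion in $\C$ yields the first estimate. Summing over these places and using \eqref{eqn:Heights} yields the second.
\end{proof}

The second lemma says that commensurability can be detected on finitely many axes.

\begin{lemma}\label{lem:Pattern}
Let $\Lambda$ and $\Gamma$ be lattices in $G$. Let $A$ be the axis of a loxodromic element of $\Lambda$, and let $\mathcal P$ be a finite union of $\Gamma$-orbits of axes of loxodromic elements of $\Gamma$. There is a finite subset $\mathcal A$ of the orbit $\Lambda A$ such that, whenever $\sigma\in G$ satisfies $\sigma\mathcal A\subset\mathcal P$, the lattices $\sigma\Lambda\sigma^{-1}$ and $\Gamma$ are commensurable.
\end{lemma}

\begin{proof}
Choose $A'\in\Lambda A$ different from $A$, and put $\Sigma:=\{\sigma\in G:\sigma A,\sigma A'\in\mathcal P\}$. The family $\mathcal P$ is locally finite, and each member has cocompact stabilizer in $\Gamma$. So there are finitely many $\Gamma$-orbits of pairs of members at distance $d(A,A')$. The pair $(A,A')$ has four distinct endpoints, so its stabilizer in $G$ is finite. Hence $\Sigma$ is a finite union of cosets $\Gamma\sigma_l$.

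For each $l$ with $\sigma_l\Lambda A\not\subset\mathcal P$, choose a member of $\Lambda A$ that $\sigma_l$ does not map into $\mathcal P$. Let $\mathcal A$ consist of these members together with $A$ and $A'$.

If $\sigma\mathcal A\subset\mathcal P$, then $\sigma\in\Sigma$, and $\sigma\Lambda A\subset\mathcal P$ by the choice of $\mathcal A$. Thus $\sigma\Lambda\subset\Sigma$ meets only finitely many cosets of $\Gamma$. So $\Lambda\cap\sigma^{-1}\Gamma\sigma$ has finite index in $\Lambda$. Being a lattice, it also has finite index in $\sigma^{-1}\Gamma\sigma$.
\end{proof}

Finally, we recall Laurent's theorem in the form that we use.

\begin{theorem}[{Laurent \cite{Lau84}}]\label{thm:Laurent}
Let $\chi_1,\dots,\chi_N:\Z^d\to\C^\times$ be homomorphisms and let $\alpha_1,\dots,\alpha_N\in\C$. Then the set $\{\nu\in\Z^d:\sum_l\alpha_l\chi_l(\nu)=0\}$ is a finite union of cosets of subgroups of $\Z^d$.
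\end{theorem}

\subsection{Identifying the geodesics of a given length}

\begin{theorem}\label{thm:Determined}
Let $\Gamma_1,\Gamma_2<G$ be $\kappa$-finite lattices, possibly equal. Let $\Lambda<G$ be a lattice, possibly with torsion, that contains a loxodromic element $g$ with $\hh(g)\ge\kappa\ell(g)$. Then every coset of a finite index normal subgroup of $\Lambda$ contains a loxodromic element $W$ with the following property.

If $W'\in\Gamma_i$ satisfies $\ell(W')=\ell(W)$, then there exists $\sigma\in\Isom(\Ha^3)$ such that $\sigma\Lambda\sigma^{-1}$ is commensurable with $\Gamma_i$ and $W'=\sigma W^{\pm1}\sigma^{-1}$ in $\Isom(\Ha^3)$.
\end{theorem}

\begin{proof}
After conjugating $\Lambda$, there is a finite Galois extension $K$ of $\Q$ that contains the entries of $\Lambda$ and the traces of $\Gamma_1$ and $\Gamma_2$. Put $\mathcal G:=\{\Gamma_1,\Gamma_2,\overline{\Gamma_1},\overline{\Gamma_2}\}$. For $\Gamma\in\mathcal G$, let $\mathcal P_\Gamma$ be the union of the $\Gamma$-orbits of the axes of its cores. The proof has three steps.

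\smallskip
{\bf Step 1:} We choose a chain in $\Lambda$.

By Lemma~\ref{lem:Generic}, the given coset contains a coset $\Omega$ of a finite index subgroup $\Lambda_1\lhd\Lambda$ that consists of generic elements. Replace $g$ by a power, so that $g\in\Lambda_1$ and the following holds:
\begin{equation}\label{eqn:Power}
\parbox{0.8\textwidth}{if $c$ is a core of some $\Gamma\in\mathcal G$, and $z(g)$ and $z(c)$ are multiplicatively dependent, then $z(g)$ is a power of $z(c)$.}
\end{equation}
This is possible because there are finitely many cores.

Let $A$ be the axis of $g$. Choose distinct axes $A_1,\dots,A_k\in\Lambda A$, with $k\ge4$, that include the set $\mathcal A$ of Lemma~\ref{lem:Pattern} for each of the families $\mathcal P_\Gamma$. Let $g_i$ be a conjugate of $g$ in $\Lambda$ with axis $A_i$. Choose $w\in\Omega$ with $wA_1\ne A_k$, which is possible because the stabilizer of an axis has infinite index. Then
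\[
W(n):=g_1^{n_1}\cdots g_k^{n_k}w
\]
is a reduced chain over $\Z^k$ with values in $\Omega$. By Lemma~\ref{lem:Closing}, there exist $n_0$ and $B$ such that, when $\min_in_i\ge n_0$, the element $W(n)$ is loxodromic and
\begin{equation}\label{eqn:Defect}
\hh(W(n))\ge\kappa\ell(W(n))-B.
\end{equation}

\smallskip
{\bf Step 2:} We choose $n$.

For this $B$ and for $\Gamma\in\mathcal G$, Definition~\ref{def:Finite} gives finitely many expressions
\[
U(m)=f_1c_1^{m_1}\cdots f_rc_r^{m_r},\qquad m\in\Z^r.
\]
For each such $U$ and each choice of sign, consider the equation
\begin{equation}\label{eqn:Diophantine}
\tr U(m)=\pm\tr W(n),\qquad(n,m)\in\Z^k\times\Z^r.
\end{equation}
Both sides are linear combinations of characters of $\Z^{k+r}$. By Theorem~\ref{thm:Laurent}, the solution set is a finite union of cosets of subgroups.

Call one of these cosets \emph{degenerate} if its projection to $\Z^k$ lies in a proper affine subspace of $\R^k$. There are finitely many cosets in all. So we can fix $n$ with $\min_in_i\ge n_0$ that lies in the projection of no degenerate coset. We put $W:=W(n)$.

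\smallskip
{\bf Step 3:} We identify $W'$.

Let $W'\in\Gamma_i$ satisfy $\ell(W')=\ell(W)$. The element $W$ is generic, so Lemma~\ref{lem:Holonomy} applies. Complex conjugation is induced by an isometry of $\Ha^3$. Applying it if necessary, we may assume that $W'\in\Gamma$ for some $\Gamma\in\mathcal G$ and that $\tr W'=\pm\tr W$.

Then $\hh(W')=\hh(W)$, so $W'$ also satisfies \eqref{eqn:Defect}. It is therefore conjugate in $\Gamma$ to some $U(m)$, and $(n,m)$ solves \eqref{eqn:Diophantine}. By the choice of $n$, there is a subgroup $\mathcal Z<\Z^k\times\Z^r$ such that $(n,m)+\mathcal Z$ consists of solutions and the first $k$ coordinate functions are linearly independent on $\mathcal Z$.

Write elements of $\mathcal Z$ as $(\nu,\nu')$. Put $p_i:=g_1^{n_1}\cdots g_i^{n_i}$, with $p_0=\mathrm{Id}$, and $b_i:=p_{i-1}g_ip_{i-1}^{-1}$. Then
\[
F(\nu,\nu'):=W(n+\nu)=b_1^{\nu_1}\cdots b_k^{\nu_k}W
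\]
is a chain over $\mathcal Z$ with linearly independent exponents. Its consecutive axes are $p_iA_i$ and $p_iA_{i+1}$, where $A_{k+1}:=wA_1$, so it is reduced.

In the same way, $U(m+\nu')$ is a chain over $\mathcal Z$ whose last factor lies in $\Gamma$ and whose loxodromic elements are $\Gamma$-conjugates of cores. Among all chains of this kind whose value at each point of $\mathcal Z$ is $\Gamma$-conjugate to $U(m+\nu')$, choose a chain $F'$ of minimal length.

We claim that $F'$ is reduced. By \eqref{eqn:Trace}, the function $\tr F$ involves $2^k$ distinct characters. Since $\tr F'=\pm\tr F$, the chain $F'$ has length at least $2$. A factor with zero exponent could be deleted. If two consecutive axes had a common endpoint, they would be equal. The two primitive elements would then be equal or mutually inverse, and the two factors could be merged, after a rotation if necessary. Either change would shorten the chain, which proves the claim.

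We now apply Proposition~\ref{prop:Chain}. The last factor of $F'$ is $\Gamma$-conjugate to $W'$, and rotations and reversal preserve this up to inversion. So we obtain $\sigma\in G$ such that $\pm\sigma W\sigma^{-1}$ is $\Gamma$-conjugate to $(W')^{\pm1}$. Moreover, each $\sigma b_i\sigma^{-1}$ has a nontrivial power in common with a $\Gamma$-conjugate $b_i'$ of a core.

These two elements have the same axis, so $\sigma p_{i-1}A_i\in\mathcal P_\Gamma$. Their eigenvalues are multiplicatively dependent, so \eqref{eqn:Power} shows that $\sigma b_i\sigma^{-1}$ is a power of $b_i'$ and hence lies in $\Gamma$. Since $p_i=b_i^{n_i}p_{i-1}$, we get $\sigma p_i\sigma^{-1}\in\Gamma$ for all $i$ by induction. As $\mathcal P_\Gamma$ is $\Gamma$-invariant,
\[
\sigma A_i=(\sigma p_{i-1}\sigma^{-1})^{-1}\,\sigma p_{i-1}A_i\in\mathcal P_\Gamma\qquad\text{for }1\le i\le k.
\]
By Lemma~\ref{lem:Pattern}, the lattices $\sigma\Lambda\sigma^{-1}$ and $\Gamma$ are commensurable. Multiplying $\sigma$ on the left by an element of $\Gamma$ completes the proof.
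\end{proof}

\section{Proofs of the main results}\label{sec:Proofs}

Fix $V$ and let $\varepsilon$ be as in Proposition~\ref{prop:Filling}. There are only finitely many arithmetic manifolds of volume at most $V$ \cite{Bor81}. Decreasing $\varepsilon$, we may assume that none of them has systole less than $\varepsilon$. Recall that only finitely many manifolds of volume at most $V$ have systole at least $\varepsilon$.

\subsection{Length sets}

\begin{proof}[Proof of Theorem~\ref{thm:Comm}]
Write $M=\Gamma\backslash\Ha^3$ and $M'=\Gamma'\backslash\Ha^3$. The two manifolds have the same systole, so Proposition~\ref{prop:Filling} applies to both. It gives constants $\kappa$ and $\kappa'$, and by symmetry we may assume that $\kappa\ge\kappa'$. Then $\Gamma'$ is $\kappa$-finite, and $\Gamma$ contains a loxodromic element $c$ with $\hh(c)=\kappa\ell(c)$.

Apply Theorem~\ref{thm:Determined} with $\Lambda=\Gamma$ and $\Gamma_1=\Gamma_2=\Gamma'$. The resulting $W$ has $\ell(W)\in L(M)=L(M')$, so some $W'\in\Gamma'$ has the same length. Hence a conjugate of $\Gamma$ is commensurable with $\Gamma'$.
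\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Complex}]
Let $M=\Gamma\backslash\Ha^3$ have volume at most $V$ and systole less than $\varepsilon$, and let $c$ and $\kappa$ be as in Proposition~\ref{prop:Filling}. Suppose that $\Gamma'\backslash\Ha^3$ has the same complex lengths as $M$. Then some $g\in\Gamma'$ has $z(g)=\pm z(c)$, and so $\hh(g)=\kappa\ell(g)$. Apply Theorem~\ref{thm:Determined} with $\Lambda=\Gamma'$ and $\Gamma_1=\Gamma_2=\Gamma$, and conclude as before.
\end{proof}

\subsection{The Laplace spectrum}

Let $M=\Gamma\backslash\Ha^3$ be closed. For $\gamma\in\Gamma\setminus\{\mathrm{Id}\}$, let $\gamma_0$ generate its centralizer. By the Selberg trace formula \cite[Chapter 5]{EGM98}, the Laplace spectrum of $M$ determines its volume and, for every $t>0$, the number
\begin{equation}\label{eqn:Weight}
\sum_{[\gamma]:\ \ell(\gamma)=t}\frac{\ell(\gamma_0)}{|z(\gamma)-z(\gamma)^{-1}|^2},
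\end{equation}
where the sum runs over conjugacy classes of $\Gamma$. All terms are positive, so the spectrum also determines $L(M)$.

\begin{proof}[Proof of Theorem~\ref{thm:Sunada}]
Sunada pairs are isospectral \cite{Sun85}. For the converse, let $M=\Gamma_1\backslash\Ha^3$ have volume at most $V$ and systole less than $\varepsilon$, and let $M'=\Gamma_2\backslash\Ha^3$ be isospectral to $M$. We regard $\Gamma_1$ and $\Gamma_2$ as subgroups of $\Isom(\Ha^3)$. By Theorem~\ref{thm:Comm}, we may conjugate $\Gamma_2$ so that it is commensurable with $\Gamma_1$.

Since $\Gamma_1$ is not arithmetic, its commensurator $\Lambda<\Isom(\Ha^3)$ is a lattice,by Margulis' theorem \cite[Chapter IX]{Mar91}. It contains both groups. Let $\Lambda^+$ be its orientation-preserving subgroup, and let $\Lambda_0<\Gamma_1\cap\Gamma_2$ be normal of finite index in $\Lambda$. Let $\chi_i(x)$ be the number of fixed points of $x\in\Lambda$ on $\Gamma_i\backslash\Lambda$. We must show that $\chi_1=\chi_2$. Both functions vanish outside $\Lambda^+$ and are constant on cosets of $\Lambda_0$. So it suffices to find one element in each coset of $\Lambda_0$ in $\Lambda^+$ at which they agree.

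Let $\kappa$ be the larger of the constants that Proposition~\ref{prop:Filling} gives for $\Gamma_1$ and $\Gamma_2$. Both lattices are $\kappa$-finite, and $\Lambda^+$ contains an element with $\hh=\kappa\ell$. Let $W$ be the element of the given coset provided by Theorem~\ref{thm:Determined}, applied to the preimage of $\Lambda^+$ in $G$. Any isometry $\sigma$ as in that theorem commensurates $\Gamma_1$, so it lies in $\Lambda$. Thus the elements of $\Gamma_i$ of length $\ell(W)$ are exactly those that are $\Lambda$-conjugate to $W^{\pm1}$. They all have the same value of $|z-z^{-1}|$. By \eqref{eqn:Weight}, the sum
\[
S_i:=\sum_{[\gamma]\subset\Gamma_i:\ \ell(\gamma)=\ell(W)}\ell(\gamma_0)
\]
is the same for $i=1$ and $i=2$.

Let $Z$ be the centralizer of $W$ in $\Lambda$. It contains $\langle W\rangle$ with finite index, and it acts on the set
\[
\{\Gamma_i\lambda\in\Gamma_i\backslash\Lambda:\lambda W\lambda^{-1}\in\Gamma_i\},
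\]
which has $\chi_i(W)$ elements. The orbits correspond to the conjugacy classes of $\Gamma_i$ that are $\Lambda$-conjugate to $W$. The stabilizer of $\Gamma_i\lambda$ is $\lambda^{-1}\langle\gamma_0\rangle\lambda$, where $\gamma=\lambda W\lambda^{-1}$. So its orbit has $[Z:\langle W\rangle]\,\ell(\gamma_0)/\ell(W)$ elements.

The same count applies to $W^{-1}$, and $\chi_i(W^{-1})=\chi_i(W)$. Hence
\[
S_i=\frac{\iota\,\ell(W)}{[Z:\langle W\rangle]}\,\chi_i(W),
\]
where $\iota=1$ if $W$ is conjugate to $W^{-1}$ in $\Lambda$, and $\iota=2$ otherwise. The factor in front of $\chi_i(W)$ is positive and independent of $i$. Therefore $\chi_1(W)=\chi_2(W)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Rigid}]
Keep the notation of the previous proof, and suppose that $\Gamma_1$ is normal in $\Lambda$. Then $\chi_1$ vanishes outside $\Gamma_1$, whereas $\chi_2$ is positive on $\Gamma_2$. Since $\chi_1=\chi_2$, we get $\Gamma_2\subset\Gamma_1$. The two groups have the same index in $\Lambda$, so they are equal.
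\end{proof}

\end{document}
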